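\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\f}{\mathfrak}

\begin{document}

\title[Compact minimal sets]{The structure of compact minimal sets in homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local structure of the compact minimal sets of an arbitrary connected subgroup of a Lie group $G$ acting on $G/\Gamma$, where $\Gamma$ is discrete. Such a set is either a real analytic submanifold or locally the product of a disc and a Cantor set. In particular, it is a submanifold as soon as it is locally connected at one point. When the subgroup is generated by one-parameter groups with real adjoint spectrum, we show that the discs are pieces of orbits of the stabilizer of the set. We deduce that the compact minimal sets of the diagonal group of a split semisimple group have topological dimension equal to the rank. We also give an application to commuting affine maps.
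\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group, $\Gamma$ a discrete subgroup, and $A$ a connected Lie subgroup, not necessarily closed, acting on $G/\Gamma$ by left translations. A nonempty closed $A$-invariant set $M$ is \emph{minimal} if every $A$-orbit in $M$ is dense in $M$. Every bounded orbit has a compact minimal set in its closure.

Two kinds of compact minimal sets are classical. For a unipotent flow they are orbits of closed subgroups, by Ratner's classification of invariant measures \cite{Ra}. For the geodesic flow of a hyperbolic surface, Morse \cite{Mo} found minimal sets which are not periodic orbits. Bowen \cite{Bw} proved that minimal sets of hyperbolic flows are one-dimensional, and Ma\~n\'e \cite{Mn} proved that those of expansive homeomorphisms are totally disconnected; see also \cite{Ka,K-Se}.

A general homogeneous flow is neither unipotent nor expansive. Minimal sets of such flows were studied by Starkov \cite{St1}; see \cite{St2} and \cite[Ch.\ 4]{K-S-S} for accounts of this work and of the smoothness of orbit closures of quasi-unipotent flows. Zeghib \cite{Ze} studied invariant sets of algebraic Anosov flows under the assumption of rectifiability. For subgroups of higher dimension, Margulis \cite{Ma2} proposed conjectures on the homogeneity of orbit closures, and Maucourant \cite{Mc} showed that the most general one fails.

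Since homogeneity cannot be expected in general, we consider two questions. (Q1): What are the possible local shapes of a compact minimal set? (Q2): Must a compact minimal set which is locally connected at some point be a smooth submanifold? For flows these belong to the circle of problems around \cite{St1}. To our knowledge they were open already for general flows having both exponential and polynomial divergence of orbits, and for general diagonalizable groups of higher rank. Our first theorem answers both, with no restriction on $G$, $\Gamma$ or $A$.

\begin{theorem}\label{main}
Let $A$ be a connected Lie subgroup of a connected Lie group $G$, let $\Gamma$ be a discrete subgroup of $G$ and let $M\subset G/\Gamma$ be a compact $A$-minimal set. Then there is an integer $d\geq0$ for which exactly one of the following holds:
\begin{enumerate}
\item[$(a)$] $M$ is a real analytic submanifold of dimension $d$.
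\item[$(b)$] Every point of $M$ has a neighbourhood in $M$ homeomorphic to $\R^d\times Z$, where $Z$ is a Cantor set, and each $\R^d\times\{z\}$ corresponds to a real analytic submanifold.
\end{enumerate}
In particular, $(a)$ holds if $M$ is locally connected at some point.
\end{theorem}

Thus no minimal set is a wildly embedded manifold or a Menger continuum, and none contains a pseudo-arc of small diameter unless it also contains a two-dimensional disc.

For a large class of subgroups the local leaves are homogeneous. Call an element $\xi$ of the Lie algebra $\f g$ of $G$ \emph{split} if $\ad\xi$ has only real eigenvalues on $\f g$. Call $A$ \emph{split} if its Lie algebra is spanned by split elements. This holds when $A$ is generated by one-parameter subgroups which are $\Ad$-unipotent or $\Ad$-diagonalizable over $\R$. By a \emph{continuum} we mean a nonempty compact connected set.

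\begin{theorem}\label{split}
Let $G,\Gamma,A,M$ be as in Theorem \ref{main} and suppose that $A$ is split. Let $H$ be the identity component of $\{g\in G\mid gM=M\}$, with Lie algebra $\f h$, and let $x\in M$. Then the following hold:
\begin{enumerate}
\item[$(a)$] If $C\subset G$ is a continuum with $e\in C$ and $Cx\subset M$, then $C\subset H$. In particular, the path components of $M$ are the $H$-orbits.
\item[$(b)$] If $\f g=\f h\oplus V$ and $\epsilon>0$ is small, then the transversal
\[\{v\in V\mid \|v\|\leq\epsilon,\ \exp(v)x\in M\}\]
is totally disconnected. If $M$ is locally connected at some point, then $M=Hx$.
\item[$(c)$] $H$ has a closed connected normal subgroup $L$, possibly trivial, such that all $L$-orbits in $M$ are compact and $AL/L$ is central in $H/L$.
\end{enumerate}
\end{theorem}

For the identity component of a split Cartan subgroup we can identify $H$.

\begin{cor}\label{cartan}
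Let $G$ be a connected semisimple Lie group whose Lie algebra is split over $\R$, let $\f a$ be a splitting Cartan subalgebra and let $A=\exp\f a$. For any discrete subgroup $\Gamma$, a compact $A$-minimal set in $G/\Gamma$ is either a compact $A$-orbit or locally the product of a piece of an $A$-orbit and a Cantor set. In particular, its topological dimension is $\dim A$.
\end{cor}

For ${\rm SL}_n(\R)/{\rm SL}_n(\Z)$ with $n\geq3$, the work of Einsiedler, Katok and Lindenstrauss \cite{E-K-L} gives the stronger conclusion that transversals have Hausdorff dimension zero. Their argument uses the arithmetic of that lattice, while Corollary \ref{cartan} holds for every $\Gamma$. We do not decide for which higher rank actions the Cantor alternative occurs.

A homeomorphism $\phi$ of $G/\Gamma$ is \emph{affine} if $\phi(gx)=\alpha(g)\phi(x)$ for some automorphism $\alpha$ of $G$. Translations and automorphisms of tori and nilmanifolds are examples.

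\begin{cor}\label{affine}
Let $M\subset G/\Gamma$ be a compact minimal set of a finitely generated abelian group of affine maps. If $M$ is locally connected at some point, then it is a real analytic submanifold.
\end{cor}

The proof of Theorem \ref{split} is an induction on $\dim G$. If $M$ contains a unipotent orbit, the theorems of Ratner and of Mozes and Shah \cite{M-S} allow us to pass to a quotient. Otherwise we stretch small continua of $M$, as in the drift argument of Margulis \cite{Ma1}, until they lie in one expanding direction. We then exclude them by Ma\~n\'e's method of nested continua. That method is designed for a single transformation. To use it in higher rank we apply it to the traces of $M$ on the expanding leaves. These traces do not change along a subgroup of codimension one, as happens for the conditional measures of Katok and Spatzier \cite{K-Sp}.

We collect the preliminaries in \S\,2 and prove Theorem \ref{split} in \S\,3. Theorem \ref{main} is deduced from it in \S\,4. The two corollaries are proved in \S\,5.

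\section{Notations and preliminaries}

Throughout, $G$ is a connected Lie group, $\Gamma$ is a discrete subgroup and $X=G/\Gamma$. Lie algebras are denoted by the corresponding gothic letters, and $J^0$ is the identity component of a Lie group $J$. The stabilizer $G_x$ of any $x\in X$ is discrete. For a compact set $M\subset X$ we put $S(M)=\{g\in G\mid gM=M\}$, a closed subgroup. A minimal set of a connected group is connected.

Fix an inner product on $\f g$. We identify each tangent space of $X$ with $\f g$ through $v\mapsto\frac{d}{dt}\exp(tv)x|_{t=0}$. This gives a Riemannian metric on $X$, and the derivative of $x\mapsto gx$ becomes $\Ad(g)$.

We call $v\in\f g$ \emph{nilpotent} if $\ad v$ is nilpotent on $\f g$. The nilpotent elements form a closed $\Ad(G)$-invariant set. A \emph{unipotent orbit} is a set $\exp(\R v)x$ with $v$ nonzero and nilpotent.

\begin{lem}\label{linear}
The following hold:
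\begin{enumerate}
\item[$(i)$] Let $B$ be an operator with real eigenvalues on a finite dimensional real vector space. If $e^{-tB}w$ is bounded for $t\geq0$, then $w=w_++w_0$, where $Bw_0=0$ and $w_+$ lies in the sum of the generalized eigenspaces with positive eigenvalues. If $e^{tB}w$ is bounded for $t\in\R$, then $Bw=0$.
\item[$(ii)$] If $v_i\to0$ in $\f g$, $g_i\in G$ and $\Ad(g_i)v_i\to w$, then $w$ is nilpotent.
\item[$(iii)$] If a subalgebra $\f h$ of $\f g$ has no nonzero nilpotent element, then every split element of $\f h$ is central in $\f h$.
\end{enumerate}
\end{lem}

\begin{proof}
Part $(i)$ follows from the Jordan form. For $(ii)$, note that $\ad(\Ad(g_i)v_i)$ and $\ad v_i$ have the same characteristic polynomial. For $(iii)$, let $\xi,v\in\f h$ with $\xi$ split and $[\xi,v]\neq0$. By $(i)$ there are $t_i$ with $r_i=\|e^{t_i\ad\xi}v\|\to\infty$. A limit point of $e^{t_i\ad\xi}(v/r_i)$ is a unit vector of $\f h$, and it is nilpotent by $(ii)$, a contradiction.
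\end{proof}

The next lemma is standard in topological dynamics.

\begin{lem}\label{minimal}
Let $M\subset X$ be a compact $A$-minimal set.
\begin{enumerate}
\item[$(i)$] If $g\in G$ normalizes $A$ and $gM\cap M\neq\emptyset$, then $g\in S(M)$.
\item[$(ii)$] Suppose $A$ is abelian and is generated by a subgroup $B$ and a one-parameter subgroup $\{a_t\}$. Then $B\langle a_t\rangle$ acts minimally on $M$ for all but countably many $t>0$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$: The set $gM$ is $A$-minimal, and two minimal sets are equal or disjoint.

$(ii)$: Suppose $M_0\subsetneq M$ is minimal for $B\langle a_t\rangle$. The sets $a_sM_0$ are pairwise equal or disjoint. Their union over $0\leq s\leq t$ is compact and $A$-invariant, so it is $M$. Hence $\{s\mid a_sM_0=M_0\}=\tau\Z$ for some $\tau>0$, and $t\in\tau\Z$. The formula $\chi(a_sy)=e^{2\pi is/\tau}$, $y\in M_0$, defines a continuous function of modulus one on $M$ with $\chi(a_sx)=e^{2\pi is/\tau}\chi(x)$. Two such functions with different $\tau$ are at uniform distance $2$. As $C(M)$ is separable, only countably many $\tau$, and hence countably many $t$, can occur.
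\end{proof}

We shall use the boundary bumping theorem in the following form.

\begin{lem}[{\cite[Ch.\ V]{Na}}]\label{bump}
Let $C$ be a continuum in a metric space, and suppose that $p\in C$ is at distance at least $r>0$ from some point of $C$. Then there is a subcontinuum of $C$ which contains $p$, lies in the closed ball of radius $r$ about $p$, and has a point at distance $r$ from $p$.
\end{lem}

Let $Q(X)$ be the set of Borel probability measures on $X$ which are invariant and ergodic under $\exp(\R v)$ for some nilpotent $v$, depending on the measure. In the next theorem $\Gamma$ need not be a lattice.

\begin{theorem}\label{RMS}
The following hold:
\begin{enumerate}
\item[$(i)$] {\rm (Ratner \cite[Theorem 1]{Ra})} The support of any $\mu\in Q(X)$ is a closed orbit of the group $\{g\in G\mid g\mu=\mu\}$.
\item[$(ii)$] {\rm (Mozes and Shah \cite[Theorem 1.1, Corollary 1.1]{M-S})} If $\mu_i\in Q(X)$ converge weakly to a probability measure $\mu$, then $\mu\in Q(X)$, and there are $g_i\to e$ in $G$ such that $\supp\mu_i\subset g_i\supp\mu$ for all large $i$.
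\end{enumerate}
\end{theorem}

The support $Y$ of a measure in $Q(X)$ has a dense one-parameter orbit, so it is connected. By $(i)$ it is therefore a closed submanifold and an orbit of a closed connected subgroup $L(Y)$ preserving the measure. The Lie algebra of $L(Y)$ is the tangent space of $Y$ at each of its points. In particular, $L(gY)=gL(Y)g^{-1}$.

\section{The structure of minimal sets of split subgroups}

In this section $A$ is split, $M\subset X$ is a compact $A$-minimal set and $H=S(M)^0$. Note that $A\subset H$. We treat separately the cases in which $M$ does and does not contain a unipotent orbit, and then prove Theorem \ref{split}.

\begin{prop}\label{unip}
Suppose that $M$ contains a unipotent orbit. Then there is a closed connected subgroup $L$ of $G$ such that the following hold, where $N=N_G(L)^0$:
\begin{enumerate}
\item[$(1)$] $\f l$ contains a nonzero nilpotent element, $A\subset N$, and $\det(\Ad(a)|_{\f l})=1$ for $a\in A$.
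\item[$(2)$] For every $y\in M$, the orbit $Ly$ is a compact subset of $M$ and carries an $L$-invariant probability measure.
\item[$(3)$] For every $y\in M$, each $g$ sufficiently close to $e$ with $gy\in M$ belongs to $N$.
\item[$(4)$] For $x\in M$, the orbit map $N/(N\cap G_x)\to X$ takes a compact subset homeomorphically onto $M$.
\end{enumerate}
\end{prop}

\begin{proof}
The closure of a unipotent orbit in $M$ carries an ergodic measure, whose support has positive dimension. Let $m\geq1$ be the largest dimension of a support $Y\subset M$ of a measure in $Q(X)$. Let $\mathcal Y$ be the family of all such supports of dimension $m$. It is $A$-invariant.

\medskip
\noindent{\bf Step 1:} We prove the following.
\begin{enumerate}
\item[$(*)$] If $y_i\in Y_i\in\mathcal Y$ and $y_i\to y$, then after passing to a subsequence there are $Y\in\mathcal Y$ containing $y$ and $h_i\to e$ such that $Y_i=h_iY$ and $y_i=h_iy$.
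\end{enumerate}
Write $Y_i=\supp\mu_i$ with $\mu_i\in Q(X)$. As $M$ is compact, we may assume that $\mu_i$ converges to a probability measure with support $Y\subset M$. By Theorem \ref{RMS}, the limit is in $Q(X)$ and $Y_i\subset g_iY$ with $g_i\to e$. Now $g_iY$ is a connected manifold of dimension at most $m$, and $Y_i$ is a compact submanifold of dimension $m$. Hence $Y_i=g_iY$ and $Y\in\mathcal Y$. The points $g_i^{-1}y_i\in Y$ tend to $y$. So $y\in Y$ and $g_i^{-1}y_i=l_iy$ with $l_i\to e$ in $L(Y)$. Take $h_i=g_il_i$.

If in $(*)$ all the groups $L(Y_i)$ are equal to one group $L$, then the Lie algebra of $L(Y)$ is $\Ad(h_i^{-1})\f l$ for every $i$. Letting $i\to\infty$, we see that $L(Y)=L$ and that the $h_i$ normalize $L$.

\medskip
\noindent{\bf Step 2:} By $(*)$, the $m$-dimensional volumes of the members of $\mathcal Y$ are bounded. Fix $Y\in\mathcal Y$, let $L=L(Y)$, and let $p$ be a unit vector in $\bigwedge^m\f l$. Then
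\[\vol(aY)=\|(\textstyle\bigwedge^m\Ad(a))p\|\,\vol(Y)\qquad(a\in A),\]
so the $A$-orbit of $p$ is bounded. By Lemma \ref{linear}\,$(i)$, every split element of $\f a$ annihilates $p$. These elements span $\f a$, and hence $A$ fixes $p$. Also $\f l$ contains the generator of the unipotent flow defining $Y$, which is nonzero as $m\geq1$. This proves $(1)$.

\medskip
\noindent{\bf Step 3:} Any $y\in M$ is a limit of points $y_i\in a_iY$ with $a_i\in A$, and $L(a_iY)=L$. By Step 1, $Ly\in\mathcal Y$. This proves $(2)$.

Let $g_i\to e$ and $g_iy\in M$, and apply Step 1 to $g_iy\in Lg_iy$. Along a subsequence we get $g_iy=h_iy$, where $h_i\to e$ and $h_i$ normalizes $L$. As $G_y$ is discrete, $g_i=h_i\in N$ for large $i$ in this subsequence. This proves $(3)$.

By $(3)$, each $N$-orbit meets $M$ in a relatively open set. Since $M$ is connected, $M\subset Nx$. By $(3)$ again, the inverse of the orbit map is continuous on $M$. This proves $(4)$.
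\end{proof}

We call a continuum $c\subset\f g$ an \emph{$M$-continuum} if $0\in c\neq\{0\}$ and $\exp(c)y\subset M$ for some $y\in M$. We call it \emph{nilpotent} if all its elements are nilpotent. For a split $\xi\in\f a$ and an $\ad\xi$-invariant subalgebra $\f u$, let $\f u^+(\xi)$ and $\f u^-(\xi)$ be the sums of the generalized eigenspaces of $\ad\xi$ in $\f u$ with positive and with negative eigenvalues. Let $\f u^\xi=\f u\cap\ker\ad\xi$. All three are subalgebras.

\begin{lem}\label{drift}
Let $\xi$ and $\f u$ be as above. Suppose that $c_i\subset\f u$ are $M$-continua with diameters tending to $0$, and that $c_i\not\subset\f u^\xi$ for all $i$.Then one of $\f u^+(\xi)$, $\f u^-(\xi)$ and $\f u^\xi$ contains a nilpotent $M$-continuum.
\end{lem}

\begin{proof}
Let $a_t=\exp(t\xi)$ and choose $y_i\in M$ with $\exp(c_i)y_i\subset M$. We may assume that the $c_i$ lie in the open unit ball. By Lemma \ref{linear}\,$(i)$, there is $t_i$ of least absolute value such that $\Ad(a_{t_i})c_i$ meets the unit sphere. Clearly $|t_i|\to\infty$. Pass to a subsequence, and replace $\xi$ by $-\xi$ if necessary, so that $t_i\to+\infty$, the points $a_{t_i}y_i$ converge to some $y\in M$, and $\Ad(a_{t_i})c_i$ converges in the Hausdorff metric to a continuum $c\subset\f u$.

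Then $c$ contains $0$ and a unit vector, and $\exp(c)y\subset M$. By Lemma \ref{linear}\,$(ii)$, $c$ is a nilpotent $M$-continuum. The choice of $t_i$ gives $\|\Ad(a_{-s})w\|\leq1$ for all $w\in c$ and $s\geq0$. Hence $c\subset\f u^+(\xi)\oplus\f u^\xi$ by Lemma \ref{linear}\,$(i)$.

Let $c_0$ be the projection of $c$ to $\f u^\xi$. If $c_0=\{0\}$, then $c\subset\f u^+(\xi)$ and we are done. Otherwise choose $s_j\to\infty$ such that $a_{-s_j}y$ converges, say to $y'$. For $w\in c$, the nilpotent elements $\Ad(a_{-s_j})w$ converge to the projection $w_0$ of $w$. So $w_0$ is nilpotent and
\[\exp(w_0)y'=\lim_j a_{-s_j}\exp(w)y\in M.\]
Thus $c_0$ is a nilpotent $M$-continuum.
\end{proof}

The next lemma is the main step. In its last two steps we adapt the argument of Ma\~n\'e \cite{Mn}.

\begin{lem}\label{mane}
Suppose that $A$ is abelian and that $M$ contains no unipotent orbit. Let $\f u$ be a subalgebra of $\f g$ normalized by $\f a$. Suppose that $\f a=\R\xi\oplus\f b$, where $[\f b,\f u]=0$ and $\f u=\f u^+(\xi)$. Then $\f u$ contains no $M$-continuum.
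\end{lem}

\begin{proof}
Let $a_t=\exp(t\xi)$ and $B=\exp\f b$. By Lemma \ref{linear}\,$(ii)$, all elements of $\f u$ are nilpotent. Let $U$ be the simply connected nilpotent Lie group with Lie algebra $\f u$. It acts on $X$ through $G$, and this action commutes with $B$. Let $d$ be a right invariant Riemannian distance on $U$.

By Lemma \ref{minimal}\,$(ii)$, we can choose $a=a_t$ such that $B\langle a\rangle$ acts minimally on $M$ and $\Ad(a)$ expands all vectors of $\f u$ by a factor of at least $8$. Let $\alpha$ be the corresponding automorphism of $U$. Then $auy=\alpha(u)ay$ and $d(\alpha(u),\alpha(v))\geq8d(u,v)$.

\medskip
\noindent{\bf Step 1:} We find $R>0$ and a nonempty $B$-invariant open subset $O$ of $M$ such that
\begin{equation}\label{sep}
z\in O,\quad uz\in O,\quad d(u,e)\leq R\quad\Longrightarrow\quad d(u,e)\leq R/8.
\end{equation}
For $z\in M$, let $F(z)=\{u\in U\mid uz\in M\}$. This is a closed set containing $e$, and
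\[F(bz)=F(z)\quad(b\in B),\qquad F(uz)=F(z)u^{-1}\quad(u\in F(z)).\]
Let $D$ run over the closed balls of $U$ with rational radii and centres in a countable dense set. Each set $\{z\in M\mid F(z)\cap D\neq\emptyset\}$ is closed. By Baire's theorem, some $x_0\in M$ lies on the boundary in $M$ of none of them. It follows that whenever $z_i\to x_0$ in $M$ and $v\in F(x_0)$, there are $v_i\in F(z_i)$ with $v_i\to v$.

The closed subgroup $P=\{u\in U\mid F(x_0)u=F(x_0)\}$ is contained in $F(x_0)$. Since $M$ contains no unipotent orbit, $P$ is discrete. Choose $R>0$ such that $e$ is the only element of $P$ within distance $R$ of $e$.

We claim that \eqref{sep} holds for $O=BO_0$, where $O_0$ is a small open neighbourhood of $x_0$ in $M$. Otherwise there are $z_i,z_i'\to x_0$ and $u_i\to u$ with
\[F(z_i')=F(z_i)u_i^{-1},\qquad R/8\leq d(u,e)\leq R.\]
Given $v\in F(x_0)$, take $v_i\in F(z_i)$ tending to $v$. Then $v_iu_i^{-1}z_i'\in M$, and so $vu^{-1}\in F(x_0)$. Interchanging $z_i$ and $z_i'$ gives $vu\in F(x_0)$. Hence $u\in P$, which contradicts the choice of $R$.

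\medskip
\noindent{\bf Step 2:} Let $y\in X$ and let $C\subset U$ be a continuum of diameter at least $R$. We show that $C$ has a subcontinuum $C'$ of diameter at least $R/8$ with $C'y\cap O=\emptyset$.

By Lemma \ref{bump}, there is a subcontinuum $C_1$ of diameter at most $R$ which contains two points at distance $R/2$. By \eqref{sep} and the right invariance of $d$, any two points of $E=\{u\in C_1\mid uy\in O\}$ are at distance at most $R/8$. By the triangle inequality, one of our two points, say $q$, is at distance at least $3R/16$ from every point of $E$. Applying Lemma \ref{bump} to $C_1$ and $q$ with $r=R/8$, we get $C'$.

\medskip
\noindent{\bf Step 3:} Suppose that $\f u$ contains an $M$-continuum. Exponentiating it in $U$ and applying a power of $a$, we obtain $y\in M$ and a continuum $C_0\subset U$ of diameter at least $R$ with $C_0y\subset M$. Define continua $C_n$ of diameter at least $R$ as follows. Choose $C_n'\subset C_n$ by Step 2, applied to the point $a^ny$, and put $C_{n+1}=\alpha(C_n')$.

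The nonempty compact sets $\alpha^{-n}(C_n')$ are decreasing. Let $u$ belong to all of them. Then $uy\in M$, and $a^nuy=\alpha^n(u)a^ny\notin O$ for all $n\geq0$. Thus the compact set
\[M_1=\{z\in M\mid a^nz\notin O\text{ for all }n\geq0\}\]
is nonempty. It is $B$-invariant and $aM_1\subset M_1$. So $\bigcap_{n\geq0}a^nM_1$ is a nonempty compact $B\langle a\rangle$-invariant subset of $M$ which misses $O$. This contradicts the choice of $a$.
\end{proof}

\begin{prop}\label{nounip}
Suppose that $M$ contains no unipotent orbit. Then $A$ is central in $H$, and Theorem \ref{split}\,$(a)$ holds for $M$.
\end{prop}

\begin{proof}
Since $HM=M$, the algebra $\f h$ has no nonzero nilpotent element. By Lemma \ref{linear}\,$(iii)$, $\f a$ is central in $\f h$. In particular, $\f a$ is abelian, and hence all its elements are split.

\medskip
\noindent{\bf Step 1:} We show that there is no nilpotent $M$-continuum. Suppose there is one. Let $\f u$ be a subalgebra of least dimension which is normalized by $\f a$ and contains a nilpotent $M$-continuum $c$.

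Let $\xi\in\f a$ with $[\xi,\f u]\neq0$. The subalgebras $\f u^\pm(\xi)$ and $\f u^\xi$ are normalized by $\f a$. By the choice of $\f u$, the proper subalgebra $\f u^\xi$ contains no nilpotent $M$-continuum. By Lemma \ref{bump}, $c$ contains arbitrarily small nilpotent $M$-continua, and none of them lies in $\f u^\xi$. Lemma \ref{drift} and the choice of $\f u$ now give $\f u=\f u^+(\xi)$ or $\f u=\f u^-(\xi)$.

It follows that the kernel $\f b$ of the linear form $\xi\mapsto\operatorname{tr}(\ad\xi|_{\f u})$ on $\f a$ centralizes $\f u$. If $\f b\neq\f a$, then we have a contradiction to Lemma \ref{mane}. So $\f a$ centralizes $\f u$, and $\exp(c)\subset S(M)$ by Lemma \ref{minimal}\,$(i)$. As $S(M)$ is a closed subgroup, all sufficiently small elements of $c$ lie in $\f h$. Thus $\f h$ has a nonzero nilpotent element, which is again a contradiction.

\medskip
\noindent{\bf Step 2:} Let $C\subset G$ be a continuum with $e\in C$ and $Cx\subset M$, and suppose that $C\not\subset H$. By Lemma \ref{bump}, the image of $C$ in $H\backslash G$ has arbitrarily small subcontinua which contain the trivial coset and some other point. Let $\f g=\f h\oplus V$. The map $v\mapsto H\exp(v)$ is a chart of $H\backslash G$ on a neighbourhood of $0$ in $V$. Since $HM=M$, we obtain $M$-continua $c_i\subset V$ with diameters tending to $0$.

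If $\f a$ centralized $c_i$, then $\exp(c_i)\subset S(M)$ by Lemma \ref{minimal}\,$(i)$. For large $i$ this would give $c_i\subset\f h\cap V=\{0\}$. Hence some element $\xi$ of a basis of $\f a$ satisfies $[\xi,c_i]\neq\{0\}$ for infinitely many $i$. By Lemma \ref{drift} with $\f u=\f g$, there is a nilpotent $M$-continuum, contrary to Step 1.
\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{split}.} We prove $(a)$ and $(c)$ by induction on $\dim G$. If $M$ contains no unipotent orbit, they follow from Proposition \ref{nounip}, with $L$ trivial.

Otherwise let $L_1$ and $N$ be the subgroups given by Proposition \ref{unip}, and put $\Gamma_1=N\cap G_x$. We regard $M$ as a compact subset of $N/\Gamma_1$. Since $L_1x$ is compact, $L_1\Gamma_1$ is closed in $N$. So $\overline\Gamma=L_1\Gamma_1/L_1$ is a closed countable, hence discrete, subgroup of $\overline G=N/L_1$. The projection $N/\Gamma_1\to\overline G/\overline\Gamma$ is a fibre bundle with compact fibres. The image $\overline A$ of $A$ is split, and the image $\overline M$ of $M$ is a compact $\overline A$-minimal set. As $L_1M=M$, the set $M$ is the full preimage of $\overline M$. Moreover $\dim\overline G<\dim G$.

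Let $C\subset G$ be a connected set with $e\in C$ and $Cx\subset M$. By Proposition \ref{unip}\,$(3)$, the map $g\mapsto Ng$ is locally constant on $C$, and so $C\subset N$. In particular $H\subset N$, and therefore $H$ is the preimage in $N$ of $\overline H=S(\overline M)^0$. If $C$ is a continuum, then its image lies in $\overline H$ by the induction hypothesis, and hence $C\subset H$. Paths in $X$ lift to $G$, so the assertion about path components follows. This proves $(a)$.

For $(c)$, take $L$ to be the preimage of the subgroup $\overline L\subset\overline H$ given by the induction hypothesis. Its orbits in $M$ are the preimages of the compact $\overline L$-orbits, so they are compact.

Finally we prove $(b)$. Take $\epsilon$ so small that $v\mapsto H\exp(v)$ is injective on the closed $\epsilon$-ball of $V$. Let $c$ be a component of the transversal and let $v_0\in c$. By $(a)$, applied at $\exp(v_0)x$, we have $\exp(c)\exp(-v_0)\subset H$. Hence $c=\{v_0\}$. Now
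\[(w,v)\mapsto\exp(w)\exp(v)x\qquad(w\in\f h,\ v\in V)\]
is a chart at $x$, in which $M$ is the product of a neighbourhood of $0$ in $\f h$ with the transversal. If $M$ is locally connected at a point, the chart at that point shows that its $H$-orbit is open in $M$. The complement of this orbit is closed and $A$-invariant, hence empty. \qed

\section{Minimal sets of arbitrary connected subgroups}

In this section we prove Theorem \ref{main}. The following example shows that some change is needed when $A$ is not split.

\begin{rem}
{\rm Let $G=\C\rtimes\R$, where $t\in\R$ acts by $e^{2\pi i\theta t}$ with $\theta$ irrational. Let $A=\R$ and $\Gamma=\Z\subset A$. Then $X=\C\times\R/\Z$, and the torus $M=\{|z|=1\}\times\R/\Z$ is minimal. But $S(M)=A$, so $M$ is not an orbit of any subgroup of $G$.}
\end{rem}

We remove the rotations by enlarging $G$ with a compact torus of automorphisms. This device is familiar from the theory of quasi-unipotent flows; see \cite{St2}.

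\begin{lem}\label{hull}
Let $G$ be simply connected and let $A$ be a connected Lie subgroup. There is a compact torus $T$ of automorphisms of $G$ preserving $A$ such that, in $G^*=G\rtimes T$, we have $AT=KA'$, where
\begin{enumerate}
\item[$(1)$] $K$ is a compact connected subgroup with $T$ in its center, and
\item[$(2)$] $A'$ is a connected split subgroup of $G^*$ which is normal in $AT$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\f s=\f s_c\oplus\f s_n$ be a Levi subalgebra of $\f a$, where $\f s_c$ is compact and $\f s_n$ has no compact factors. Let $\f q$ be the Lie algebra of the Zariski closure of $\Ad(A)$. It consists of derivations of $\f g$ preserving $\f a$, and $[\f q,\f q]\subset\ad\f a$. So $\ad\f s$ is a Levi subalgebra of $\f q$. By the structure theory of real algebraic groups,
\[\f q=\f n\rtimes(\ad\f s\oplus\f t\oplus\f c).\]
Here $\f n$ is an ideal of nilpotent operators, $\f t\oplus\f c$ is abelian and commutes with $\ad\f s$, the algebra $\f c$ is diagonalizable over $\R$, and $\f t$ is the Lie algebra of a compact torus $T\subset{\rm Aut}(\f g)={\rm Aut}(G)$. The elements of $\f t$ map $\f s$ into the center of $\f g$. As $\f s$ is perfect, they annihilate it. Hence the connected subgroup $K$ with Lie algebra $\f s_c\oplus\f t$ satisfies $(1)$.

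The adjoint action on $\f g$ is a homomorphism $\f a\rtimes\f t\to\f q$. Let $\f r$ be the preimage of the ideal $\f n+\f c$. Then $\f a\rtimes\f t=\f r\rtimes(\f s\oplus\f t)$. So $\f a'=\f r+\f s_n$ is an ideal complementary to $\f k$. The elements of $\f r$ have real eigenvalues on $\f g$ and act trivially on $\f g^*/\f g$, while $\f s_n$ is spanned by nilpotent elements. The connected subgroup $A'$ with Lie algebra $\f a'$ therefore satisfies $(2)$, and $AT=KA'$.
\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{main}.} Passing to the universal cover of $G$ changes neither $X$ nor the orbits of $A$. So we may use Lemma \ref{hull} and its notation. The space $X^*=G^*/\Gamma$ contains $X$, and $(t,x)\mapsto tx$ is an analytic diffeomorphism from $T\times X$ onto $X^*$. Let $\pi:X^*\to X$ be the projection $tx\mapsto x$.

\medskip
\noindent{\bf Step 1:} The compact set $TM=\pi^{-1}(M)$ is $AT$-minimal. Let $M'\subset TM$ be $A'$-minimal. Its translates $kM'$, $k\in K$, are $A'$-minimal, so they are pairwise equal or disjoint. Their union is compact and $AT$-invariant, and hence $KM'=TM$.

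Fix $x\in M$. Replacing $M'$ by a translate, we may assume that $x\in M'$. Let $\f h$ be the Lie algebra of $S(M')\subset G^*$ and let $K_0=K\cap S(M')$. Put $\f k_0=\f k\cap\f h$ and $\f t_0=\f t\cap\f h$, and choose subspaces with
\[\f k=(\f t+\f k_0)\oplus E,\qquad \f h=\f t_0\oplus W,\qquad \f g^*=\f h\oplus V.\]
The number
\[d=\dim E+\dim W=\dim\f k-\dim\f t+\dim\f h-\dim\f k_0\]
does not change when $M'$ is translated by $K$, so it is independent of $x$.

By Theorem \ref{split}\,$(b)$, the set $Z=\{v\in V\mid\|v\|\leq\epsilon,\ \exp(v)x\in M'\}$ is totally disconnected for small $\epsilon$. Moreover,
\begin{equation}\label{chart}
(\sigma,w,v)\mapsto\exp(\sigma)\exp(w)\exp(v)x\qquad(\sigma\in\f t_0,\ w\in W,\ v\in V)
\end{equation}
is a chart of $X^*$ near $x$, in which $M'$ is given by $v\in Z$. Let $D$ be the closed $\epsilon$-ball in $E\oplus W$, and define
\[\psi:D\times Z\to M,\qquad\psi(\eta,w,v)=\pi\big(\exp(\eta)\exp(w)\exp(v)x\big).\]

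\medskip
\noindent{\bf Step 2:} We show that, for small $\epsilon$, the map $\psi$ is a homeomorphism onto a neighbourhood of $x$ in $M$, and an analytic embedding on each $D\times\{v\}$.

Suppose that $\psi(\eta,w,v)=\psi(\eta',w',v')$. Put $q=\exp(w)\exp(v)x$ and $q'=\exp(w')\exp(v')x$. Then $t\exp(\eta)q=\exp(\eta')q'$ for some $t\in T$ close to $e$. Since $q,q'\in M'$, we have $\exp(-\eta')t\exp(\eta)\in K_0$. The closed subgroup $TK_0$ has Lie algebra $\f t+\f k_0$, which is complementary to $E$. Hence $\eta=\eta'$ and $t\in T\cap K_0$. So $t=\exp(\sigma)$ with $\sigma\in\f t_0$ small, and the chart \eqref{chart} gives $(w,v)=(w',v')$. Thus $\psi$ is injective. As $D\times Z$ is compact, it is a homeomorphism onto its image.

Let $x_i\to x$ in $M$, and write $x_i=k_iq_i$ with $k_i\in K$ and $q_i\in M'$. Along a subsequence, $k_i\to k$ and $q_i\to q$. Since $kq=x\in M'$, we have $k\in K_0$. Replacing $(k_i,q_i)$ by $(k_ik^{-1},kq_i)$, we may assume that $k_i\to e$ and $q_i\to x$. Write $k_i=t_i\exp(\eta_i)k_i'$, where $t_i\in T$, $\eta_i\in E$ and $k_i'\in K_0$, and all three factors tend to $e$. Let $(\sigma_i,w_i,v_i)$ be the coordinates of $k_i'q_i$ in \eqref{chart}. As $T$ is central in $K$, we get $x_i=\pi(x_i)=\psi(\eta_i,w_i,v_i)$ for large $i$ in the subsequence. Therefore the image of $\psi$ is a neighbourhood of $x$.

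The kernel of the derivative of $\pi$ is $\f t$. If $\eta\in E$, $w\in W$ and $\eta+w\in\f t$, then $w\in\f k_0$. This forces $\eta=0$, and then $w\in W\cap\f t_0=\{0\}$. So the analytic map $\psi(\cdot,\cdot,0)$ is an immersion at the origin. By continuity, each $\psi(\cdot,\cdot,v)$ is an immersion on $D$ when $\epsilon$ is small.

\medskip
\noindent{\bf Step 3:} By Step 2, there are an open disc $D'\subset D$ about $0$ and a compact open set $Z'\subset Z$ containing $0$ such that $\psi(D'\times Z')$ is open in $M$. Let $M_0$ be the set of points near which $M$ is an analytic submanifold of dimension $d$. It is open and $A$-invariant, so it is either $M$ or empty. In the first case $(a)$ holds. In the second case $Z'$ has no isolated point. It is then a Cantor set, and $(b)$ holds. A set satisfying $(b)$ is not locally connected at any point, which completes the proof. \qed

\section{Cartan subgroups and commuting affine maps}

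In this section we prove the two corollaries.

\medskip
\noindent{\it Proof of Corollary \ref{cartan}.} It suffices to show that a compact $A$-minimal set $M$ contains no unipotent orbit. Indeed, Proposition \ref{nounip} then shows that $\f h$ centralizes $\f a$, so that $H=A$. By Theorem \ref{split}\,$(b)$, the transversals are totally disconnected. If one of them has an isolated point close to $0$, then some $A$-orbit is open in $M$, and so it equals $M$. Otherwise they are locally Cantor sets.

Suppose that $M$ contains a unipotent orbit. Let $L$ and $N$ be as in Proposition \ref{unip}, and fix $x\in M$.

\medskip
\noindent{\bf Step 1:} The root spaces of $\f a$ are one-dimensional. So $\f l$ is the sum of $\f l\cap\f a$ and the root spaces for a closed set $\Phi$ of roots. By Proposition \ref{unip}\,$(1)$, the roots in $\Phi$ add up to zero. Hence so do those in $\Phi_u=\{\beta\in\Phi\mid-\beta\notin\Phi\}$. The set $\Phi_u$ is closed and disjoint from $-\Phi_u$, so it lies in a system of positive roots \cite[Ch.\ VI, \S\,1.7]{Bou}. It must therefore be empty.

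Consequently $\f l=\f s\oplus\f c$, where $\f s$ is split semisimple with splitting Cartan subalgebra $\f s\cap\f a$, and $\f c\subset\f a$ is the center of $\f l$. As $\f l$ has a nonzero nilpotent element, $\f s\neq0$. The connected group $N$ normalizes $\f s$ and $\f c$. It centralizes $\f c$, since $\ad\f c$ is diagonalizable. Let $S$ be the connected adjoint group of $\f s$, and define $\rho:N\to S$ by $\rho(n)=\Ad(n)|_{\f s}$. Then $\rho(L)=S$, and conjugation by $n$ on $L$ depends only on $\rho(n)$.

\medskip
\noindent{\bf Step 2:} By Proposition \ref{unip}\,$(2)$, $L\cap G_x$ is a cocompact lattice in $L$. The closure of its image has finite covolume in $S$. So this image is Zariski dense, by Borel's density theorem \cite{Bo}. Hence there are $\gamma_1,\dots,\gamma_k\in L\cap G_x$ whose images have trivial common centralizer in $S$.

If $\gamma\in N\cap G_x$ and $\rho(\gamma)$ is close enough to $e$, then each $\gamma\gamma_j\gamma^{-1}$ is close to $\gamma_j$, and hence equal to it. So $\rho(\gamma)=e$. Thus $\Delta=\rho(N\cap G_x)$ is discrete, and it is a cocompact lattice in $S$.

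The induced map from $M\subset N/(N\cap G_x)$ to $S/\Delta$ is onto, because $LM=M$. So $\rho(A)$ acts minimally on $S/\Delta$. But $\rho(A)$ lies in a Cartan subgroup of $S$, and every Cartan subgroup has a compact orbit in $S/\Delta$, by Prasad and Raghunathan \cite[Theorem 2.8]{P-R}. Such an orbit is a proper closed invariant subset, a contradiction. \qed

\medskip
\noindent{\it Proof of Corollary \ref{affine}.} We may assume that $G$ is simply connected. The derivative of an affine map is that of its automorphism, so these automorphisms commute. The real Zariski closure of the group they generate in ${\rm Aut}(\f g)={\rm Aut}(G)$ is abelian and has finitely many components.

On passing to a subgroup of finite index, $M$ splits into finitely many disjoint minimal sets, which are permuted transitively by affine maps. So we may assume that $M$ is minimal for an affine action $n\mapsto\phi_n$ of $\Z^k$ whose automorphisms $\alpha_n$ lie in a connected abelian Lie subgroup of ${\rm Aut}(G)$. Then $n\mapsto\alpha_n$ extends to a continuous homomorphism $s\mapsto\alpha_s$ on $\R^k$.

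Let $\widehat X$ be the quotient of $\R^k\times X$ by the relation $(s+n,y)\sim(s,\phi_n(y))$. The formulas
\[r[s,y]=[r+s,y]\quad(r\in\R^k),\qquad g[s,y]=[s,\alpha_{-s}(g)y]\quad(g\in G)\]
define a transitive action of the connected group $G\rtimes_\alpha\R^k$ on $\widehat X$, with discrete stabilizers. The image $\widehat M$ of $\R^k\times M$ is a compact $\R^k$-minimal set. In the open subset $(-\frac12,\frac12)^k\times X$ of $\widehat X$, it coincides with $(-\frac12,\frac12)^k\times M$. Hence $\widehat M$ is locally connected at some point. By Theorem \ref{main} it is an analytic submanifold, and therefore so is $M$. \qed

\end{document}
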